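\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{question}{Question}[section]
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\bE}{\mathbf E}
\newcommand{\bR}{\mathbf R}
\newcommand{\cyc}{\operatorname{cyc}}

\begin{document}

\title{\large\bf WHEELS, RANDOM WALKS\\[2mm] AND THE NUMBER OF VASSILIEV INVARIANTS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that the space of rational Vassiliev knot invariants of degree at most $n$ has dimension at most $(n!)^{1-c}$, for an absolute constant $c>0$ and all large $n$. The earlier upper bounds were smaller than $n!$ by an exponential factor only. We filter uni-trivalent diagrams by their disjoint short cycles, find a relation between two cycles of equal length, and amplify this relation by a random walk on a symmetric group. The same estimate follows for the finite type invariants of string links and of homology spheres.
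\end{abstract}

\tableofcontents

\section{Introduction}

Few counting problems of knot theory have been solved. Rational knots are the best known exception. Ernst and Sumners \cite{ES} counted them by crossing number, and Stoimenow \cite{St2} refined this count in many ways, meeting the Fibonacci numbers twice. He recalls there an older problem in which these numbers had been expected, and which turned out far harder: to find the dimension of the space of primitive Vassiliev invariants of degree $n$. In degrees $2,\dots,12$ this dimension is
\[
1,\ 1,\ 2,\ 3,\ 5,\ 8,\ 12,\ 18,\ 27,\ 39,\ 55
\]
(see \cite{BN,Kn}), so the Fibonacci pattern ends in degree $8$. The order of growth of the sequence is not known even roughly. It is the subject of this paper.

Lower bounds come from Lie algebras. Chmutov and Duzhin \cite{CD2} proved superpolynomial growth. Following a suggestion of Kontsevich, Dasbach \cite{Da2} obtained the bound $e^{a\sqrt n}$ for every $a<\pi\sqrt{2/3}$.

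Upper bounds come from spanning sets. There are at most $(2n-1)!!$ chord diagrams of degree $n$. Chmutov and Duzhin \cite{CD1} reduced the bound to $(n-1)!$, and Ng \cite{Ng} to $(n-2)!/2$. Stoimenow \cite{St1} introduced regular linearized chord diagrams, and with them gained an exponential factor, which Bollob\'as and Riordan \cite{BR} enlarged. Zagier \cite{Za} then found that the number of these diagrams is asymptotic to a constant multiple of
\[
n!\,\sqrt n\,\bigl(6/\pi^2\bigr)^n .
\]
As far as I know, this has remained the best upper bound (see \cite{CDM} for a survey). It leaves open the possibility that, up to an exponential factor, there are as many Vassiliev invariants as chord diagrams.

We will exclude this possibility, and prove the bound
\[
(n!)^{1-c}
\]
for a constant $c>0$ and large $n$. Thus no estimate of the form $n!/a^n$ is sharp, whatever the value of $a$.

We work with uni-trivalent diagrams. In \S\ref{Swh} we state the result for them, and filter them by their families of disjoint cycles, called wheels. Modulo diagrams with shorter cycles, the legs of a wheel commute. The main relation is found in \S\ref{Stwo}: the legs of two nearby wheels of equal length can carry only Young diagrams that are almost rectangular. In \S\ref{Sbl} we deduce that the legs of a large block of such wheels carry only small representations of the symmetric group. Disjoint blocks would save just a power of $\log n$ for each leg. To save a power of $n$, we let two systems of blocks overlap like the vertices of a tree. In \S\ref{Srw} the resulting dimension is bounded by a trace, and the trace by the return probability of a random walk. In \S\ref{Sfind} we show that all but few diagrams contain such systems of blocks. Applications are given in \S\ref{Sapp}.

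Several of the tools are familiar. Symmetrizing the legs of a cycle is the Poincar\'e--Birkhoff--Witt argument of \cite{BN}. The description of two-loop diagrams by polynomials is standard; see \cite{Da1,MO}. Sums of transpositions are evaluated as in \cite{DS}. The expansion of a trace in cycles of a random permutation resembles that of T\'oth \cite{To}, and the decay of return probabilities on trees goes back to Kesten \cite{Ke}.

We should say what is not achieved. Our constant is very small ($c=10^{-17}$; it has not been optimized). The bound is still superexponential, so it does not decide whether the growth can be of Fibonacci type. The proof also needs coefficients of characteristic zero.

\subsection{Preliminaries and notations}

Logarithms are to base $2$. The letter $C$ denotes absolute constants, which may change from line to line, and $n$ is assumed large.

Graphs may have loops and multiple edges, which count as cycles of length $1$ and $2$. The \emph{loop number} of a graph is its first Betti number.

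A \emph{diagram} is a graph with vertices of valence $1$ and $3$, with a cyclic order of the half-edges at each trivalent vertex. Its \emph{degree} is half the number of vertices. A connected diagram of degree $n$ with $u$ univalent vertices has loop number $n+1-u$. Let $\cD_n$ be the real vector space spanned by the connected diagrams of degree $n$, modulo the AS and IHX relations \cite{BN}. We allow $u=0$. The dimension is the same over the rationals.

By \cite{Ko,BN}, the graded space of Vassiliev invariants of framed knots is dual to the polynomial algebra on the part of $\bigoplus_n\cD_n$ with $u>0$. For unframed knots the generator of degree $1$ is omitted.

For a Young diagram $\lambda$ with $N$ boxes, let $[\lambda]$ be the irreducible representation of the symmetric group $S_N$. Its dimension $\dim\lambda$ is the number of standard tableaux of shape $\lambda$. We use the following facts (see \cite{Ja}, and \cite{DS} for the second).
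\begin{itemize}
\item[(R1)] If $[\lambda]$ has a non-zero vector fixed by a Young subgroup $S_{a_1}\times\dots\times S_{a_M}$, where $\sum a_i=N$, then $\lambda$ has at most $M$ rows. If the first row of $\lambda$ has at least $a$ boxes, then $[\lambda]$ has a non-zero vector fixed by $S_a$.
\item[(R2)] The sum of all transpositions acts on $[\lambda]$ as the scalar $z(\lambda)$, the sum over all boxes of column number minus row number.
\item[(R3)] The central idempotent of $[\lambda]$ in $\bR[S_N]$ has coefficients of absolute value at most $(\dim\lambda)^2/N!$.
\end{itemize}
We write $\cyc(\pi)$ for the number of cycles of a permutation $\pi$, and $\bE$ for expectation. The average of $x^{\cyc(\pi)}$ over $S_t$ is $x(x+1)\cdots(x+t-1)/t!$.

\section{Wheels}\label{Swh}

Our goal is the following estimate.

\begin{theorem}\label{main}
With $\gamma=10^{-16}$, we have $\dim\cD_n\le C^n\,n^{(1-\gamma/2)n}$.
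\end{theorem}

The proof will be completed in \S\ref{Sfind}. Throughout we set
\[
k_0=10^{14},\qquad \Lambda=\lfloor 20\log n\rfloor ,
\]
so that $k_0\gamma=1/100$.

A \emph{packing} of a diagram is a family of pairwise disjoint cycles of length at most $\Lambda$. These cycles are called \emph{wheels}. Each vertex of a wheel has one half-edge not on the wheel, called a \emph{leg}. The \emph{profile} of the packing is $m=(m_1,\dots,m_\Lambda)$, where $m_k$ is the number of wheels of length $k$. Profiles are ordered lexicographically.

Let $F_{\ge m}$ and $F_{>m}$ be the subspaces of $\cD_n$ spanned by the diagrams with a packing of profile $\ge m$ and $>m$, respectively. Put $Q_m=F_{\ge m}/F_{>m}$. Then
\begin{equation}\label{sum}
\dim\cD_n=\sum_m\dim Q_m,
\end{equation}
and the sum has at most $(2n+1)^\Lambda\le C^n$ terms. The space $Q_m$ is spanned by the diagrams whose greatest profile is $m$. The order was chosen to have the following property.
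\begin{itemize}
\item[$(*)$] Let $k\le\Lambda$. If a diagram has a packing with $m_j$ wheels of each length $j<k$, and one further cycle of length $<k$ disjoint from these, then it lies in $F_{>m}$.
\end{itemize}
By AS we can, and will, orient the vertices of every wheel as in a plane drawing with all legs pointing outward.

\begin{lemma}\label{sym}
Let a diagram have a packing of profile $m$. Its class in $Q_m$ does not change when the legs of one wheel are permuted.
\end{lemma}

\begin{proof}
It suffices to exchange two neighboring legs. By IHX the difference is a diagram in which these two legs meet at a new vertex, joined to the wheel by a single leg. The wheel has become shorter, and $(*)$ applies.
\end{proof}

It will be convenient to build diagrams from labelled parts. Fix $m$ and $u$, and put $\ell=\sum_k km_k$ and $t=2n-u-\ell$. Take $m_k$ wheels of length $k$ for each $k$, with numbered legs, and further $t$ oriented trivalent vertices and $u$ univalent ones. Let $\Omega$ be the set of the legs and of the half-edges at the further vertices.

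A \emph{configuration} is a perfect matching $x$ of $\Omega$. It defines a diagram. Let $[x]\in Q_m$ be the class of this diagram if it is connected, and $0$ otherwise. Permutations of $\Omega$ act on configurations. The class $[x]$ is unchanged by the group $R$ which permutes the $u$ univalent vertices, permutes the $t$ trivalent ones, and rotates their half-edges.

The \emph{contracted graph} of $x$ is obtained by shrinking each wheel to a vertex. By lemma \ref{sym}, this graph, with its wheel vertices marked, determines $[x]$ up to sign.

\section{Two wheels of equal length}\label{Stwo}

We first consider diagrams with two loops.

\begin{lemma}\label{twoloop}
Consider connected diagrams of loop number two with $a$ univalent vertices, of which $q$ carry distinct labels and the others are indistinguishable. Assume
\[
a+q\le 3k-7 .
\]
Then, modulo AS and IHX, every such diagram is a linear combination of diagrams of the same kind that contain a cycle of length less than $k$.
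\end{lemma}

\begin{proof}
The diagram consists of a \emph{frame}, which is a theta graph or a dumbbell, and of rooted trees attached to the edges of the frame. We call these trees \emph{hairs}. A hair is \emph{plain} if it is a single edge ending in an unlabelled vertex. A hair that is not plain and has no labelled vertex contains two unlabelled ends with a common neighbor. Then the diagram vanishes by AS. So we may assume that at most $q$ hairs are not plain.

The IHX relation has two consequences.
\begin{itemize}
\item[(a)] The three ways to attach a given hair next to a trivalent vertex of the frame have sum zero.
\item[(b)] Exchanging neighboring hairs on an edge changes the diagram by one with fewer hairs.
\end{itemize}
By (a) we can remove all hairs from the bridge of a dumbbell. IHX on the bridge then gives two theta frames with the same hairs. Thus it suffices to treat theta frames. By induction on the number $s\le a$ of hairs, we may work modulo diagrams with fewer hairs.

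Fix the $s$ hairs, of which $q'\le q$ are not plain. Direct the three edges of the frame from one vertex to the other, and orient all points of attachment alike with respect to this direction. Let $U$ be the plane spanned by vectors $e_1,e_2,e_3$ with $e_1+e_2+e_3=0$. Assign to $e_{i_1}\otimes\dots\otimes e_{i_s}$ the diagram whose $j$-th hair is on the edge $i_j$. By (a) and (b) this gives a well-defined linear map on
\[
Y=\operatorname{Sym}^{s-q'}U\otimes U^{\otimes q'} .
\]
Put $\alpha=s-k+3$. If at least $\alpha$ hairs are on the edge $i$, the other two edges form a cycle of length at most $s-\alpha+2=k-1$. Let $Y_i\subset Y$ be spanned by the corresponding tensors. We must show that $Y_1+Y_2+Y_3=Y$.

With respect to a basis $(e_i,e_j)$ of $U$, the space $Y_i$ contains all weight vectors of degree at least $\alpha$ in $e_i$. By the Clebsch--Gordan formula, $Y$ is a direct sum of $GL(U)$-modules
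\[
{\det}^{\,b}\otimes\operatorname{Sym}^{s-2b}U\qquad\text{with }b\le q' .
\]
If $\alpha\le b$, such a summand lies in $Y_i$. Otherwise $Y_i$ contains its subspace given by $e_i^{\alpha-b}\cdot\operatorname{Sym}^{k-3-b}U$.

A linear functional on $\operatorname{Sym}^{s-2b}U$ is a binary form of degree $s-2b$ on $U$. It annihilates this subspace exactly when it has a zero of order at least $k-2-b$ at the point $e_i$ of the projective line. Now $s+b\le a+q\le 3k-7$, which means $3(k-2-b)>s-2b$. So a form with three such zeros vanishes, and the summand lies in $Y_1+Y_2+Y_3$.
\end{proof}

\begin{corr}\label{garnir}
In a configuration $x$, let two wheels of length $k$ be joined by a path of the contracted graph with at most $d$ interior vertices, none of which is a wheel of length less than $k$. Let $Z$ be a set of at least $k+4d+3$ legs of the two wheels, not containing the two legs on the path. Then
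\[
\sum_{\pi\in S_Z}[\pi x]=0 .
\]
\end{corr}

\begin{proof}
Either all the diagrams $\pi x$ are connected or none is, so assume they are. By lemma \ref{sym} we may reorder the legs of each wheel in the interior of the path, so that the path uses just one of its edges. We get a path in the diagram with $p\le 2d$ interior vertices.

Cut out this path together with the two wheels. It is a diagram of loop number two with $a=2k-2+p$ ends. Summing over $S_Z$ makes the ends in $Z$ indistinguishable, and leaves $q=a-|Z|$ labelled ones. We have
\[
a+q=4k-4+2p-|Z|\le 3k-7 .
\]
Apply lemma \ref{twoloop}, and put the resulting diagrams back in place. Each has a cycle of length less than $k$, disjoint from all wheels of $x$ of length less than $k$. Now use $(*)$.
\end{proof}

\section{Blocks of wheels}\label{Sbl}

The loss $4d$ in corollary \ref{garnir} is linear in the distance, while a ball in a trivalent graph can have exponential size. This allows us to apply the corollary to all pairs among very many wheels. The next definition describes the arrangement we will use. The data $m$ and $u$ remain fixed.

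\begin{defi}\label{scheme}
A \emph{scheme} consists of a set of wheels of length at least $k_0$, called \emph{active}, and, for each $k$, of two partitions of the set of active wheels of length $k$ into \emph{blocks}. The legs numbered $1$ and $2$ of an active wheel are its \emph{stems}. Its other legs are \emph{free}.

Let $I_k$ be the bipartite graph whose vertices are the blocks of the two partitions, and in which each active wheel of length $k$ is an edge joining its two blocks. We require:
\begin{itemize}
\item[(i)] all valences in $I_k$ are at least $k^{20}$ and less than $2k^{20}$;
\item[(ii)] all cycles of $I_k$ are longer than $\log n/(1600\log k)$;
\item[(iii)] the total number $\nu$ of free legs is at least $n/100$.
\end{itemize}
A configuration \emph{fits} the scheme if the following holds for all $k$ and $i=1,2$. Any two wheels of length $k$ in a block of the $i$-th partition are joined in the contracted graph by a path which begins and ends with their $i$-th stems. This path has at most $\lfloor800\log k\rfloor$ interior vertices, and none of them is an active wheel or a wheel of length less than $k$.
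\end{defi}

Fix a scheme, and let $X$ be the set of configurations that fit it. The required paths use no free leg. So $X$ is invariant under all permutations of the free legs, and also under $R$. These groups act orthogonally on $\bR^X$ with its standard scalar product.

Let $\cV\subset\bR^X$ consist of the functions $x\mapsto\varphi([x])$, where $\varphi$ is a linear functional on $Q_m$. Then $\dim\cV$ is the dimension of the span of the classes $[x]$ with $x\in X$.

\begin{lemma}\label{block}
Let $B$ be a block of wheels of length $k$, with $N$ free legs in all. Let $S_N$ permute these legs. There is a central idempotent $e_B\in\bR[S_N]$ that fixes $\cV$ pointwise, and whose coefficients have absolute value at most $k^{4N}/N!$.
\end{lemma}

\begin{proof}
Let $B$ have $M$ wheels. Put $l=k-2$ and $d=\lfloor 800\log k\rfloor$, so that $N=lM$. Every $w\in\cV$ has two properties.
\begin{itemize}
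\item It is invariant under permutations of the free legs of each wheel (lemma \ref{sym}).
\item For any two wheels of $B$, it is annihilated by the symmetrizer of any $k+4d+3$ of their $2l$ free legs (corollary \ref{garnir}).
\end{itemize}
Central idempotents of $\bR[S_N]$ preserve both properties. So let $w\ne0$ have them and be isotypic of shape $\lambda$ under $S_N$. We will restrict the possible $\lambda$.

Choose two wheels of $B$. The symmetrizers above are closed under conjugation in $S_{2l}$. Hence the two-sided ideal they generate annihilates $w$. By (R1), under $S_{2l}$ the vector $w$ involves only shapes $(l+j,l-j)$ with $j\le 4d+4$.

Let $\tau$ be the sum of the $l^2$ transpositions that exchange a free leg of one of the two wheels with a free leg of the other. By (R2), $\tau$ multiplies the component of $w$ of shape $(l+j,l-j)$ by
\[
z(l+j,l-j)-l(l-1)=j(j+1)-l .
\]
For $k\ge k_0$ we have $(4d+4)(4d+5)\le l/1000$. Therefore
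\[
\langle w,\tau w\rangle\le-0.999\,l\,\|w\|^2 .
\]
Sum this over all pairs of wheels, and add the transpositions within single wheels. Since $M\ge k^{20}$, we find
\[
z(\lambda)\le M\binom l2-0.999\,l\binom M2\le-0.995\,\frac{N(M-1)}2 .
\]

On the other hand, $\lambda$ has at most $M$ rows by (R1). A column of height $b$ contributes at least $-b(b-1)/2$ to $z(\lambda)$. Call a column \emph{low} if $b\le M/2$. If $\theta N$ boxes lie in low columns, then
\[
z(\lambda)\ge-\Bigl(1-\frac\theta2\Bigr)\frac{N(M-1)}2 .
\]
It follows that $\theta\le1/100$.

Let $\cL$ be the set of all shapes with $N$ boxes, at most $N/100$ of which lie in low columns. Such a shape has fewer than $2l$ columns that are not low. A standard tableau is determined by the column of each entry. Record this column if it is not low, and a special symbol otherwise. Then record the columns of the remaining entries. Since $N<2k^{21}$, this gives
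\[
\sum_{\lambda\in\cL}\dim\lambda\le(2l)^N N^{N/100}\le k^{2N}.
\]
Let $e_B$ be the sum of the central idempotents of the shapes in $\cL$, and apply (R3).
\end{proof}

\section{Counting by a random walk}\label{Srw}

We now apply the idempotents of the two partitions alternately. Each application costs a factor $k^4$ for each free leg. It also moves the leg one step in a graph that locally is a tree of valence at least $k^{20}$. The gain from the second effect exceeds the cost.

\begin{prop}\label{walk}
For fixed $m$ and $u$, the classes of all configurations that fit some scheme span a space of dimension at most $C^n n^{(1-10^{-5})n}$.
\end{prop}

\begin{proof}
A scheme with $\nu$ free legs has at most $\nu/(k_0-2)$ active wheels. So there are at most
\[
2^{2n}\,n^{2\nu/(k_0-2)}\le C^n n^{\nu/1000}
\]
such schemes. As $\nu\ge n/100$, it suffices to prove for each of them that
\begin{equation}\label{goal}
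\dim\cV\le C^n\,n^{n-\nu/500}.
\end{equation}

\medskip\noindent\emph{Reduction to a trace.}
For each length $k$ of active wheels, let $\beta_k$ be the largest odd integer not exceeding $\log n/(2000\log k)$. Since $k\le\Lambda$, these numbers tend to infinity uniformly with $n$, and
\begin{equation}\label{beta}
\Lambda^{-2}n^{1/2000}\le k^{\beta_k}\le n^{1/2000}.
\end{equation}
Let $P_{k,i}$ be the product of the $e_B$ over the blocks of the $i$-th partition for length $k$. It is an orthogonal projection of $\bR^X$. Put
\[
E=\prod_k\;\underbrace{P_{k,1}P_{k,2}P_{k,1}\cdots P_{k,1}}_{\beta_k\text{ factors}} ,
\]
and let $\rho$ be the average over $R$. The factors for different $k$ are positive semidefinite, and commute with each other and with $\rho$. Thus $\rho E$ is positive semidefinite. It is the identity on $\cV$, so
\[
\dim\cV\le\operatorname{tr}(\rho E).
\]

Define a random permutation $\pi$ of the free legs by replacing every occurrence of an $e_B$ in $E$ by an independent uniform permutation of the free legs of $B$. We call each factor $P_{k,i}$ a \emph{round}. Let $\sigma\in R$ be uniform and independent of $\pi$. For a free leg $y$ on a wheel of length $k$, write $\omega_y=k^{\beta_k}$. Lemma \ref{block} gives
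\begin{equation}\label{trace}
\dim\cV\le\Bigl(\prod_y\omega_y^4\Bigr)\;\bE\,\operatorname{Fix}(\sigma\pi),
\end{equation}
where $\operatorname{Fix}$ is the number of perfect matchings of $\Omega$ left invariant.

\medskip\noindent\emph{Invariant matchings.}
Let a permutation of $\Omega$ have $z$ cycles. An invariant matching induces an involution on these cycles, for which there are at most $2^zz^{z/2}$ choices. A cycle can be matched with itself in at most one way. It can be matched with a given other cycle in at most as many ways as its length. The product of all cycle lengths is at most $2^{|\Omega|}$, and $|\Omega|\le 6n$. Hence there are at most $C^nn^{z/2}$ invariant matchings.

The permutations $\sigma$ and $\pi$ act on disjoint parts of $\Omega$. A cycle of $\sigma$ on the trivalent vertices gives at most three cycles on their half-edges. Thus the average contribution of $\sigma$ to $n^{z/2}$ is at most
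\[
\frac{(3n^{3/2})^t}{t!}\cdot\frac{(3n)^u}{u!}\le C^nn^{t/2}.
\]
If $\pi$ fixes $f$ free legs, it has at most $\ell-(\nu-f)/2$ cycles on the set of all $\ell$ legs. Since $t+\ell\le2n$, we obtain
\begin{equation}\label{fix}
\bE\,\operatorname{Fix}(\sigma\pi)\le C^n\,n^n\;\bE\,n^{-(\nu-f)/4}.
\end{equation}

\medskip\noindent\emph{Return probabilities.}
Follow one free leg $y$, on a wheel of length $k$, through the $\beta=\beta_k$ rounds. In each round it moves to a uniformly chosen wheel of its current block. So the successive blocks perform a simple random walk on $I_k$.

If $\pi$ fixes $y$, this walk is back at its start after $\beta-1$ steps. By condition (ii) of definition \ref{scheme}, it then lifts to a closed walk in the universal covering tree. Half of its steps go toward the start, and by (i) each such step has conditional probability at most $k^{-20}$. Hence $y$ is fixed with probability at most $2^\beta k^{-10(\beta-1)}$.

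Different legs do not move independently. However, a uniform permutation of $N$ objects takes $j$ given ones to prescribed distinct places with probability
\[
(N-j)!/N!\le(e/N)^j .
\]
So the probability of any given family of trajectories exceeds its value for independent legs by at most a factor $e$ for each leg and round. Also $(2e)^\beta k^{-10(\beta-1)}\le k^{-9\beta}$. Summing over trajectories, we see that $\pi$ fixes all members of a set $Z$ of free legs with probability at most $\prod_{y\in Z}\omega_y^{-9}$. Consequently
\[
\bE\,n^{-(\nu-f)/4}\le\sum_Z n^{-(\nu-|Z|)/4}\prod_{y\in Z}\omega_y^{-9}
=\prod_y\bigl(\omega_y^{-9}+n^{-1/4}\bigr)\le\prod_y 2\omega_y^{-9},
\]
where the last step uses \eqref{beta}.

Together with \eqref{trace} and \eqref{fix} this gives $\dim\cV\le C^nn^n\prod_y2\omega_y^{-5}$. By \eqref{beta} we have $2\omega_y^{-5}\le2\Lambda^{10}n^{-1/400}\le n^{-1/500}$, and \eqref{goal} follows.
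\end{proof}

\section{Finding the blocks}\label{Sfind}

It remains to show that most diagrams fit a scheme. The difficulty is that a wheel may be surrounded by shorter ones, through which paths are not allowed to pass. We need a way to locate the parts of a graph where balls grow exponentially.

For a set $U$ of vertices of a graph $A$, let $e(U)$ be the number of edges within $U$. Let $e(U,U')$ be the number of edges between two disjoint sets. Put
\[
\psi(A)=\max_U\,\bigl(e(U)-1.2\,|U|\bigr),
\]
and fix a set $H(A)$ that maximizes $e(U)-1.1\,|U|$. The empty set is allowed in both cases.

\begin{lemma}\label{core}
\mbox{}
\begin{itemize}
\item[(a)] If $A$ has no cycle of length $\le2r$, then every vertex of $H(A)$ has at least $1.1^r$ vertices of $A$ within distance $r$.
\item[(b)] Let $A'$ be obtained from $A$ by adding a tree $T$ of diameter at most $D$ and some edges from $T$ to $A$. Call such an edge \emph{near} if its end in $A$ is within distance $10$ of $H(A)$ in $A$. If $A'$ has no cycle of length $\le D+25$, then $\psi(A')-\psi(A)$ is at most the number of near edges.
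\end{itemize}
\end{lemma}

\begin{proof}
Write $H=H(A)$.

(a) By maximality, every $S\subset H$ meets at least $1.1|S|$ edges within $H$. Let $S$ be a ball of radius less than $r$ in the subgraph induced on $H$. It spans a tree, so at least $0.1|S|$ of these edges leave it. They end at distinct vertices. Thus each increase of the radius multiplies the size of the ball by at least $1.1$.

(b) Let $U$ attain $\psi(A')$. Divide it into $U_0=U\cap H$, the remaining part $U_1$ in $A$, and the part in $T$. Let $a$ be the number of edges within $U$ from $T$ to $A$. Maximality of $H$ gives $e(U_1)+e(U_1,H)\le1.1|U_1|$. As $T$ is a tree, we get
\[
\psi(A')\le\psi(A)-0.1\,|U_1|+a .
\]
Every vertex of $U$ has at least two edges within $U$, for otherwise we could remove it. So each of the $a$ edges that is not near can be continued within $U$, away from $T$, to a path with $10$ vertices after $T$. Since there are no short cycles, these paths do not return to $T$ and are pairwise disjoint in $A$. They avoid $H$, and so lie in $U_1$. Hence $0.1|U_1|$ is at least the number of those among the $a$ edges that are not near.
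\end{proof}

\begin{prop}\label{find}
The space $Q_m$ is spanned by classes of configurations that fit a scheme, together with at most $C^nn^{(1-\gamma/2)n}$ further elements.
\end{prop}

\begin{proof}
Take a connected diagram $\Gamma$ with greatest profile $m$, and a packing of this profile. Replace each wheel $W$, of length $k$, by a balanced binary tree $T(W)$ with the same legs. This tree has at most $k$ vertices and diameter at most $2\log k$.

The resulting graph $G$ is connected, has at most $2n$ vertices, and all its valences are at most $3$. With its trees marked, it determines the class of $\Gamma$ in $Q_m$ up to sign. If there are $\mu$ wheels, the loop number of $G$ is
\[
h=n+1-u-\mu .
\]
Put $g=\frac12\log n$. Let $G'$ be a maximal subgraph of $G$ that contains all vertices and all trees $T(W)$, and has no cycle of length $\le g$. It is connected. Let $h'$ be its loop number.

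\medskip\noindent{\bf Case 1:} $h'\le(1-\gamma)n$.
There are at most $C^n$ choices for a spanning tree of $G'$, with its markings and with the positions of all other half-edges. The other $h'$ edges of $G'$ can be added in at most $C^nn^{h'}$ ways. Each of the $h-h'$ remaining edges of $G$ joins vertices at distance at most $g$ in $G'$. So, given one end, there are at most $C\sqrt n$ choices for the other. The number of graphs $G$ in this case is therefore at most
\[
C^n\,n^{(h+h')/2}\le C^n\,n^{(1-\gamma/2)n}.
\]
Their classes are the further elements in the statement.

\medskip\noindent{\bf Case 2:} $h'>(1-\gamma)n$.
We will construct a scheme. Note that $\mu\le\gamma n+1$. Hence the wheels of length less than $k_0$ have at most $n/100+k_0$ vertices in all. List the other wheels as $W_1,\dots,W_s$, with lengths $k_1\ge\dots\ge k_s\ge k_0$. \emph{Withdraw} each of them independently with probability $1/20$, and \emph{retain} it otherwise.

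For $1\le i\le s+1$, let $A_i$ be the subgraph of $G'$ induced on the vertices that belong to no wheel and on the trees of the retained $W_j$ with $j<i$.

The graph $A_1$ has no cycle of length $\le\Lambda$, since the profile $m$ is greatest. As $1.1^{\lfloor\Lambda/2\rfloor}>2n$, lemma \ref{core}(a) shows that $H(A_1)$ is empty. So $\psi(A_1)=0$.

For the whole vertex set $U$ of $G'$ we have $e(U)-1.2|U|\ge h'-1-0.4n$. Deleting a vertex lowers this quantity by less than $2$. The expected number of vertices missing from $A_{s+1}$ is at most $n/10+n/100+k_0$. Therefore
\begin{equation}\label{psi}
\bE\,\psi(A_{s+1})\ge(0.38-\gamma)n-C .
\end{equation}

Call $W_i$ \emph{good} if at least two of its legs lie on edges of $G'$ that end in $A_i$, within distance $10$ of $H(A_i)$ in $A_i$. The trees have diameter $O(\log\log n)$, which is much less than $g$. In particular no edge of $G'$ joins two legs of one wheel, and lemma \ref{core}(b) applies. It shows that $\psi(A_{i+1})-\psi(A_i)$ is at most $k_i$ if $W_i$ is good, and at most $1$ otherwise. By \eqref{psi} and the bound on $\mu$, the expected total length of the good wheels is at least $n/3$.

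Whether $W_i$ is good depends only on the choices made for $j<i$. So the expected total length of the good withdrawn wheels is at least $n/60$. Fix a choice for which this value is reached. For each good withdrawn wheel select two legs as in the definition of goodness. They will be its first and second stems.

Now fix $k$. Let $A^{(k)}$ be the subgraph of $G'$ induced on the vertices that belong to no wheel and on the trees of all retained wheels of length at least $k$. It contains $A_i$ whenever $k_i=k$. Put $r=\lceil184\log k\rceil$, so that $1.1^r\ge k^{23}$ and $2r\le g$. In the rest of the proof, distances are taken in $A^{(k)}$.

By lemma \ref{core}(a), the outer end of each stem of a good withdrawn wheel of length $k$ is within distance $10$ of a vertex whose $r$-ball has at least $k^{23}$ elements. Among all vertices with this last property, choose a maximal set of \emph{centers} at mutual distance more than $2r$. Their $r$-balls are disjoint, so there are at most $2n/k^{23}$ centers. Assign to each stem a center within distance $2r+10$ of its outer end.

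Form a bipartite graph on two copies of the set of centers. Each good withdrawn wheel of length $k$ is an edge, joining the centers of its first and second stem. Repeatedly delete vertices of valence less than $k^{20}$, together with their edges. At most $4n/k^3$ wheels are lost, of total length at most $4n/k^2$.

Declare the surviving wheels active. Divide the edges at each surviving vertex into blocks of at least $k^{20}$ and fewer than $2k^{20}$ wheels. This defines the two partitions, and condition (i) of definition \ref{scheme} holds. So does (iii), because
\[
\nu\ge\Bigl(1-\frac2{k_0}\Bigr)\Bigl(\frac n{60}-\sum_{k\ge k_0}\frac{4n}{k^2}\Bigr)\ge\frac n{100}.
\]

For two wheels in a block of the $i$-th partition, the outer ends of their $i$-th stems are joined in $A^{(k)}$ by a path of length at most $4r+20\le750\log k$. This path avoids all withdrawn wheels and all wheels shorter than $k$. Its image in the contracted graph contains a path as required for fitting.

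Finally consider a cycle of length $j$ in $I_k$. Join the stems of its consecutive wheels by the paths just found, and the two stems of each wheel $W$ through $T(W)$. We obtain a closed walk in $G'$ of length at most $800j\log k$. It passes exactly once through each of these stems, since $A^{(k)}$ contains no withdrawn wheel. Hence it contains a cycle, and $800j\log k>g$. This is condition (ii).

By lemma \ref{sym} we may number the legs of each active wheel so that the stems come first. Then $\Gamma$ is, up to sign, the class of a configuration that fits the scheme.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
There are at most $2n+1$ values of $u$. So propositions \ref{walk} and \ref{find} give $\dim Q_m\le C^nn^{(1-\gamma/2)n}$ for every $m$. Now use \eqref{sum}. Enlarging $C$ takes care of small $n$.
\end{proof}

\section{Further applications}\label{Sapp}

Throughout this section $c=10^{-17}$. We begin with the statement announced in the introduction.

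\begin{corr}\label{knots}
For all large $n$, the space of rational Vassiliev knot invariants of degree at most $n$ has dimension at most $(n!)^{1-c}$.
\end{corr}

\begin{proof}
By \cite{Ko,BN}, the dimension is at most the sum of $\prod_i\dim\cD_{n_i}$ over all sequences of positive integers $n_i$ with $\sum n_i\le n$. There are $2^n$ such sequences. By theorem \ref{main}, each product is at most $C^nn^{(1-\gamma/2)n}$. Since $\gamma/2>c$, the claim follows from Stirling's formula.
\end{proof}

Diagrams without univalent vertices were allowed throughout. This gives a result on $3$-manifolds.

\begin{corr}
For all large $n$, the space of rational finite type invariants of integral homology $3$-spheres of order at most $3n$, in the sense of Ohtsuki, has dimension at most $(n!)^{1-c}$.
\end{corr}

\begin{proof}
By \cite{GO,Le}, the associated graded space is zero in orders not divisible by $3$. In order $3j$ it is dual to the degree $j$ part of the polynomial algebra on connected diagrams with $u=0$. Argue as for corollary \ref{knots}.
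\end{proof}

\begin{corr}
Fix $r$. For all large $n$, the space of rational Vassiliev invariants of degree at most $n$ of string links with $r$ strands has dimension at most $(n!)^{1-c}$.
\end{corr}

\begin{proof}
By \cite{BN2}, we must consider diagrams whose univalent vertices have one of $r$ colors. The proof of theorem \ref{main} needs two changes. The count in case 1 of proposition \ref{find} gains a factor $r^{2n}$. In the definition of configurations we fix the number of vertices of each color, and let $R$ preserve colors. Then the factor $(3n)^u/u!\le e^{3n}$ in the proof of proposition \ref{walk} occurs once for each color. Both changes only make $C$ depend on $r$. The conclusion follows as before.
\end{proof}

\begin{rem}
The value of $c$ comes from case 1 of proposition \ref{find}, and in the end from the size of $k_0$. The argument of \S\ref{Sbl} needs wheels whose length is large compared with the square of their distance. A diagram covered by wheels of small length is only counted, and no relation between these wheels is used.
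\end{rem}

Relations between such short wheels would be needed to answer the following by our method.

\begin{question}
Is $\dim\cD_n\le(n!)^{\varepsilon}$ for every $\varepsilon>0$ and large $n$? Is $\dim\cD_n$ even bounded exponentially?
\end{question}

\end{document}
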